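\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Lq}{(\!(q)\!)}

\title{\large\bfseries CONSTANCY OF CHOW MOTIVES\\ OVER RATIONALLY CONNECTED BASES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}\small
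\textbf{Abstract.}
We prove that a smooth projective family of complex varieties of dimension at most four over a smooth projective rationally connected base has constant relative Chow motive. In particular, the rational Chow rings of its fibers are canonically isomorphic, and every cycle class on one fiber extends to the total space. No finite-dimensionality of motives is assumed. In higher dimension the same conclusions hold whenever the homologically trivial cycles on the fibers are smash-nilpotent, for instance when their Griffiths groups are torsion. The proof reduces the problem to the invertibility of one element of the quantum Chow ring of a fiber, which we deduce from symplectic topology and a nilpotence theorem.
\end{quotation}

\section{Introduction}

A smooth projective family over a projective rationally connected variety need not be isotrivial. One can blow up a moving subvariety, or projectivize a vector bundle whose isomorphism class jumps. Its Hodge structures, however, cannot vary: the base is simply connected, and the theorem of the fixed part applies \cite{Gri}. The conjectures on algebraic cycles predict that the Chow motives of the fibers cannot vary either. To derive this one would use the Hodge conjecture on a product of two fibers, followed by Kimura's finite-dimensionality conjecture \cite{Kim}. In this paper we prove the prediction unconditionally for fibers of dimension at most four, and for several classes of fibers of any dimension.

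\begin{theorem*}[see Theorems \ref{thm:nil} and \ref{thm:RC}]
Let $f\colon X\to B$ be a smooth projective morphism with connected fibers, where $B$ is a smooth projective rationally connected complex variety. Assume that each fiber $V$ satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] $\dim V\le 4$;
\item[(b)] every uniruled closed subvariety of $V$ has dimension at most $3$;
\item[(c)] every homologically trivial cycle on $V$ is smash-nilpotent.
\end{enumerate}
Let $F$ be any fiber. Then $X$ and $F\times B$ have isomorphic relative Chow motives over $B$, with rational coefficients. The restriction $\CH(X)\to\CH(F)$ is surjective, and its kernel does not depend on the fiber. The Chow motives of any two fibers are canonically isomorphic as algebras.
\end{theorem*}

Condition (c) holds if the Griffiths groups of $V$ are torsion, and Voevodsky \cite{Voe} conjectured that it always holds. It concerns only $V$, and nothing is asked of cycles on $V\times V$ or on $X$. We have not been able to remove the hypothesis on the fibers. For arbitrary fibers of dimension at least five, the theorem remains conditional on this case of Voevodsky's conjecture.

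The closest earlier results are cohomological. Deligne \cite{Del} proved the degeneration of the rational Leray spectral sequence. Seidel \cite{Sei} attached an invertible element of quantum cohomology to a Hamiltonian fibration over the sphere by counting its sections. Lalonde, McDuff and Polterovich \cite{LMP,McD} used these counts to extend cohomology classes from a fiber to the total space. Abouzaid, McLean and Smith \cite{AMS} obtained an integral splitting over $\PP^1$, and Bai, Pomerleano and Xu \cite{BPX} obtained a splitting with coefficients in any field over stably rational bases. We take the idea of extending classes along sections from \cite{LMP,McD}, and we use the invertibility of Seidel's element without reproving it. Our contribution is the passage from cohomology to rational equivalence.

\medskip

Let us describe this passage when $B=\PP^1$. Sections of $f$ define an element $s_a$ of the quantum Chow ring of the fiber $X_a$. They also define an extension operator $S_a$ from cycles on $X_a$ to cycles on $X$. If $r_a$ denotes restriction to $X_a$, we show that
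\[
r_aS_a(x)=s_a\star x,\qquad r_bS_ar_a(\alpha)=s_b\star r_b(\alpha),
\]
as identities of Chow correspondences. Suppose that $s_a$ and $s_b$ are invertible. The first identity makes $r_a$ split surjective, and the second makes $r_b$ factor through $r_a$. Neither conclusion involves the Novikov variable, so both hold for ordinary Chow motives.

The symplectic inverse of $s_a$ counts sections of the fibration with the inverse clutching loop. That fibration does not come with an algebraic structure, so it inverts $s_a$ only modulo homologically trivial cycles. It remains to control such cycles under the quantum product. In dimension at most four, the geometry of rational curves shows that the quantum product of two of them is algebraically trivial. This suffices by the nilpotence theorem of Voevodsky and Voisin.

\medskip

Section \ref{sec:gen} sets up the quantum Chow ring and gives a criterion for lifting units from cohomology. Section \ref{sec:nil} verifies the criterion under each of (a), (b) and (c). The two identities above are proved in Section \ref{sec:seidel}. They are applied in Section \ref{sec:const}, first over the projective line and then over a general rationally connected base.

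\subsection*{Notation and conventions}

Varieties are complex, and Chow groups and cohomology have rational coefficients.
\begin{description}
\item[$\CH(V)$] the total Chow group of a smooth variety $V$.
\item[$\CH(V)_{\hom}$] the kernel of the cycle class map $\cl$.
\item[$h(V)$] the contravariant Chow motive of a smooth projective variety $V$.
\item[$A\Lq$] Laurent series with coefficients in the vector space $A$.
\end{description}
Elements of $\CH(V\times V')\Lq$ are composed as correspondences, and they need not be homogeneous. We write identities between them by applying both sides to a class $x\in\CH(V)$. Such a formula is always meant for $x\in\CH(T\times V)$, with $T$ an arbitrary smooth projective variety. Taking $T=V$ and $x$ the diagonal gives the equality of correspondences.

\section{Quantum Chow rings}\label{sec:gen}

\subsection{The product}

Let $V$ be a connected smooth projective variety with an ample line bundle $L$. Put
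\begin{equation}\label{eq:prod}
x\star y=\sum_\beta q^{L\cdot\beta}\,\ev_{3*}\big(\ev_1^*x\cdot\ev_2^*y\cap[\Mb_{0,3}(V,\beta)]^{\vir}\big).
\end{equation}
Finitely many classes $\beta$ contribute to each power of $q$, and the term $\beta=0$ is the intersection product. Behrend \cite{Beh} proved the axioms of Behrend and Manin \cite{BM} for the virtual classes, in the Chow groups of the moduli stacks. Consequently $\star$ is commutative, associative and unital as a correspondence. It makes $\CH(V)\Lq$ a ring, the \textbf{quantum Chow ring}, and $\cl$ is a homomorphism from it to the small quantum cohomology $H^\bullet(V)\Lq$. The series with homologically trivial coefficients form an ideal. So do the series with algebraically trivial coefficients.

\subsection{Lifting units}

\begin{definition}
We call $V$ \textbf{quantum conservative} if, for every $L$, each element of $\CH(V)\Lq$ whose class is invertible in quantum cohomology is itself invertible.
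\end{definition}

A cycle $x$ on $V$ is \textbf{smash-nilpotent} if its external power $x^{\times N}\in\CH(V^N)$ vanishes for some $N$. We use the following result twice.

\begin{theorem}[Voevodsky \cite{Voe}, Voisin \cite{Voi1}]\label{thm:VV}
An algebraically trivial cycle on a smooth projective variety is smash-nilpotent. An algebraically trivial self-correspondence is nilpotent under composition.
\end{theorem}

\begin{lemma}\label{lem:units}
Suppose that for every $L$, each $j\in\CH(V)_{\hom}\Lq$ has a power $j^{\star m}$ all of whose coefficients are smash-nilpotent. Then $V$ is quantum conservative.
\end{lemma}

\begin{proof}
First let $k$ be a series with smash-nilpotent coefficients. Write $k=k_-+k_+$, where $k_+$ collects the positive powers of $q$. The $N$-fold quantum product is a series of correspondences from $V^N$ to $V$, so $x^{\times N}=0$ implies $x^{\star N}=0$. Thus $k_-$ is a finite sum of nilpotent elements of a commutative ring, and is nilpotent. The element $1-k_+$ is invertible by the geometric series. Hence $1-k$ is invertible. Since $1-j$ divides $1-j^{\star m}$, the element $1-j$ is invertible for every $j\in\CH(V)_{\hom}\Lq$.

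Now suppose that $\cl(s)$ is invertible. The image of $\cl$ is a finite-dimensional algebra over the field $\QQ\Lq$. Multiplication by $\cl(s)$ is injective on this image, hence surjective. So there is an $s'$ with $s\star s'=1-j$ and $j\in\CH(V)_{\hom}\Lq$. It follows that $s$ is invertible.
\end{proof}

\section{Nilpotence theorems}\label{sec:nil}

In this section $\equiv$ denotes algebraic equivalence, applied to series coefficient by coefficient. A homologically trivial divisor or zero-cycle is algebraically trivial. In particular, the two equivalence relations agree in dimension at most two.

\subsection{Varieties with few zero-cycles}

The next lemma is due to Bloch and Srinivas \cite{BS}. We recall the argument because we need it for one-cycles as well as in codimension two.

\begin{lemma}\label{lem:BS}
Let $V$ be smooth and projective of dimension at most four. If $\CH_0(V)$ is supported on a closed subset $S$ of dimension at most two, then $x\equiv0$ for every $x\in\CH(V)_{\hom}$.
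\end{lemma}

\begin{proof}
By \cite{BS}, the diagonal is a sum $\Gamma_1+\Gamma_2$, with $\Gamma_1$ supported on $S\times V$ and $\Gamma_2$ supported on $V\times D$ for a divisor $D$. Lift these cycles to resolutions $\widetilde S$ and $\widetilde D$. It suffices to treat $x$ of codimension two or of dimension one. Let the diagonal act from the first factor to the second in the former case, and from the second to the first in the latter.

The action of $\Gamma_1$ on $x$ passes through a homologically trivial cycle on $\widetilde S$. The action of $\Gamma_2$ passes through a homologically trivial divisor on $\widetilde D$ in the former case, and a homologically trivial zero-cycle on $\widetilde D$ in the latter. All these cycles are algebraically trivial.
\end{proof}

The lemma applies to uniruled threefolds, with $S$ an ample divisor. It also applies to fourfolds whose maximal rationally connected (MRC) quotient has dimension at most two, with $S$ a multisection.

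\subsection{Quantum products of homologically trivial cycles}

\begin{proposition}\label{prop:product}
Assume that $\dim V\le4$, or that every uniruled closed subvariety of $V$ has dimension at most three. Then
\[
x\star y\equiv x\cdot y\qquad\text{for all }x,y\in\CH(V)_{\hom}.
\]
\end{proposition}

\begin{proof}
Fix $\beta\ne0$. The virtual class in \eqref{eq:prod} is a rational combination of classes $\mu_*[W]$, where $W$ is irreducible, smooth and projective and $\mu\colon W\to\Mb_{0,3}(V,\beta)$ is a morphism. It suffices to prove
\begin{equation}\label{eq:W}
\ev_1^*x\cdot\ev_2^*y\equiv0\quad\text{on }W.
\end{equation}
We may replace $W$ by a smooth projective generically finite cover, since this only rescales $\mu_*[W]$.

The image of each stable map is a connected union of rational curves. After passing to a cover, we can therefore choose for $i=1,2$ a non-contracted component $C_i$ of the generic curve whose image contains the image of the $i$-th marked point. Let $D_i\subset V$ be the closure of the locus swept out by $C_i$. It is irreducible and uniruled, and it contains $\ev_i(W)$.

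Suppose that $\dim D_1\le3$. After a further cover, $\ev_1$ factors through a resolution of $D_1$. The pullback of $x$ to that resolution is algebraically trivial by Lemma \ref{lem:BS}, and \eqref{eq:W} follows. The case $\dim D_2\le3$ is symmetric.

In the remaining case $V=D_1=D_2$ is a uniruled fourfold. By Lemma \ref{lem:BS} we may assume that its MRC quotient has dimension three. There is then a dense open $V^\circ\subset V$ and a smooth proper morphism $\pi\colon V^\circ\to Z^\circ$ with fibers $\PP^1$, such that any rational curve meeting a very general fiber is contained in it \cite[IV.5]{Kol1}. The curves $C_1$ sweep out $V$, so at a very general point of $W$ the image of $C_1$ is a very general fiber. By connectedness the whole stable map lands in that fiber. Hence
\[
\pi\circ\ev_1=\pi\circ\ev_2
\]
as dominant rational maps $W\dashrightarrow Z^\circ$.

Choose a smooth projective threefold $Z$ and a dense open $U\subset Z$, generically finite and dominant over $Z^\circ$, such that $V^\circ\times_{Z^\circ}U\cong U\times\PP^1$ over $U$. Resolve the rational map $Z\times\PP^1\dashrightarrow V$ by blowing up smooth centers outside $U\times\PP^1$. This gives morphisms $\nu\colon V'\to V$ and $p\colon V'\to Z$. Let $\eta\in\CH^1(V')$ be the pullback of a point of $\PP^1$.

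The centers have dimension at most two, so their homologically trivial cycles are algebraically trivial. The same holds on $Z$ outside codimension two. The blowup and projective bundle formulas therefore give
\[
\nu^*x\equiv p^*x_0+\eta\cdot p^*x_1,\qquad
\nu^*y\equiv p^*y_0+\eta\cdot p^*y_1,
\]
with $x_k,y_l\in\CH^2(Z)$. After one more cover of $W$, the common map $\pi\circ\ev_i$ lifts to a dominant morphism $g\colon W\to Z$, and each $\ev_i$ lifts to a morphism $e_i\colon W\to V'$ with $p\circ e_i=g$. The left side of \eqref{eq:W} is then algebraically equivalent to
\[
\sum_{k,l\in\{0,1\}}e_1^*\eta^k\cdot e_2^*\eta^l\cdot g^*(x_k\cdot y_l).
\]
This is zero because $\CH^4(Z)=0$.
\end{proof}

\begin{theorem}\label{thm:nil}
A connected smooth projective variety satisfying one of the conditions {\rm(a), (b), (c)} of the introduction is quantum conservative.
\end{theorem}

\begin{proof}
Under (c), apply Lemma \ref{lem:units} with $m=1$. Under (a) or (b), let $j\in\CH(V)_{\hom}\Lq$. Proposition \ref{prop:product} and induction give $j^{\star m}\equiv j^m$, the power for the intersection product. The coefficients of $j$ have positive codimension, so $j^m=0$ for $m>\dim V$. By Theorem \ref{thm:VV}, the coefficients of $j^{\star m}$ are then smash-nilpotent, and Lemma \ref{lem:units} applies.
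\end{proof}

\section{Seidel correspondences}\label{sec:seidel}

In this section $f\colon X\to\PP^1$ is an arbitrary smooth projective morphism with connected fibers. Let $i_a\colon X_a\to X$ be the inclusion of a fiber, and put $r_a=i_a^*$. Let $\varphi\in\CH^1(X)$ be the class of a fiber. For every $a$ we have
\begin{equation}\label{eq:phi}
\varphi\cdot\alpha=i_{a*}r_a\alpha,\qquad r_a\varphi=0.
\end{equation}
Fix an ample line bundle $L$ on $X$, and use it to define the quantum products of $X$ and of all its fibers.

\subsection{Vertical curves and sections}

Write the product of $X$ as $\sum_{d\ge0}\star_d$, where $\star_d$ collects the classes with $\varphi\cdot\beta=d$. Associativity holds separately in each total degree $d$.

A stable map with $d=0$ lands in a fiber. On its domain $C$, the pullback of $T_{\PP^1}$ is trivial and $H^1(C,\mathcal O_C)=0$. The virtual class is therefore the one for the family of targets $X/\PP^1$. By base change \cite[\S7]{BF}, its Gysin restriction to $a$ is the virtual class for $X_a$. This gives
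\begin{equation}\label{eq:vert}
r_a(\alpha\star_0\alpha')=r_a\alpha\star r_a\alpha'.
\end{equation}
The divisor axiom gives $\varphi\star_0\alpha=\varphi\cdot\alpha$. For $d=1$ it gives
\[
\Theta(\alpha):=\varphi\star_1\alpha
=\sum_{\varphi\cdot\beta=1}q^{L\cdot\beta}\,\ev_{2*}\big(\ev_1^*\alpha\cap[\Mb_{0,2}(X,\beta)]^{\vir}\big).
\]

\begin{definition}
The \textbf{Seidel element} and the \textbf{extension operator} at $a$ are
\[
s_a=r_a\Theta(\varphi)\in\CH(X_a)\Lq,\qquad S_a=\Theta\circ i_{a*}\in\CH(X_a\times X)\Lq.
\]
\end{definition}

\begin{theorem}[Seidel \cite{Sei}, McDuff \cite{McD}]\label{thm:seidel}
The class $\cl(s_a)$ is invertible in the quantum cohomology of $X_a$.
\end{theorem}

Let us explain the translation from the cited statement. A K\"ahler form in $c_1(L)$ makes $f$ a Hamiltonian fibration over $S^2$, so $f$ is obtained by clutching along a loop of Hamiltonian diffeomorphisms of $X_a$. The class $\cl(s_a)$ is characterized by
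\[
\int_{X_a}\cl(s_a)\smile c=\sum_{\varphi\cdot\beta=1}q^{L\cdot\beta}\langle\varphi,\varphi,i_{a*}c\rangle^X_{0,3,\beta}.
\]
Algebraic and symplectic Gromov--Witten invariants agree \cite{Sie}. Moreover, $c_1(L)$ differs from the coupling class of the fibration by a multiple of $\varphi$. Hence, up to a power of $q$, the class $\cl(s_a)$ is the Seidel element of the loop, with the Novikov variables specialized by symplectic area. The element of the inverse loop is its inverse. This is proved in \cite{McD} for every closed symplectic fiber.

\subsection{Two identities}

\begin{proposition}\label{prop:ids}
For all $a,b\in\PP^1$, the following hold as identities of correspondences:
\begin{align}
r_bS_ar_a(\alpha)&=s_b\star r_b\alpha,\label{eq:ab}\\
r_aS_a(x)&=s_a\star x.\label{eq:aa}
\end{align}
\end{proposition}

\begin{proof}
Take the part with $d=1$ of $(\varphi\star\varphi)\star\alpha=\varphi\star(\varphi\star\alpha)$. Since $\varphi\star_0\varphi=0$, it reads
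\[
\Theta(\varphi)\star_0\alpha=\Theta(\varphi\cdot\alpha)+\varphi\cdot\Theta(\alpha).
\]
Applying $r_b$ and using \eqref{eq:phi} and \eqref{eq:vert} gives \eqref{eq:ab}.

We do not yet know that $r_a$ is surjective, so \eqref{eq:aa} needs a separate argument. Choose a coordinate on $\PP^1$ with $a=1$. Fix $\beta$ with $\varphi\cdot\beta=1$, and put $M=\Mb_{0,4}(X,\beta)$ and $t_k=f\circ\ev_k$. Let $N\subset M$ be the closed substack
\[
t_1=1,\qquad t_3=0,\qquad t_4=\infty,
\]
and let $[N]$ be the corresponding refined Gysin pullback of $[M]^{\vir}$.

The stabilization map $\mathrm{st}\colon M\to\Mb_{0,4}$ and the maps $t_k$ all factor through $\Mb_{0,4}(\PP^1,1)$. In that space, the three conditions define the fiber of the universal curve over the point $(\PP^1;1,0,\infty;\id)$ of $\Mb_{0,3}(\PP^1,1)$. Both $t_2$ and $\mathrm{st}$ are isomorphisms on this fiber. The value $t_2=1$ corresponds to the boundary point $\delta=(12|34)$. Hence the Gysin pullbacks of $[N]$ along $t_2=1$ and along $\mathrm{st}=\delta$ are the same class on the same substack. We compute the pushforward of this class under $(\ev_1,\ev_2)$ to $X_a\times X_a$ in two ways.

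First use the condition $t_2=1$. The conditions at the third and fourth markings are insertions of $\varphi$, and the divisor axiom removes them. What remains is the restriction of $(\ev_1,\ev_2)_*[\Mb_{0,2}(X,\beta)]^{\vir}$ to $X_a\times X_a$. This is the $\beta$-term of $r_aS_a$.

Next use the condition $\mathrm{st}=\delta$. Refined Gysin maps commute, so we may impose it before the other three. The splitting axioms of \cite{BM,Beh} identify $\delta^![M]^{\vir}$ with the sum of the pushforwards of the virtual classes of
\[
\Mb_{0,\{1,2,\bullet\}}(X,\beta')\times_X\Mb_{0,\{3,4,\bullet\}}(X,\beta''),\qquad\beta'+\beta''=\beta.
\]
The conditions $t_3=0$ and $t_4=\infty$ force $\varphi\cdot\beta''=1$, and so $\varphi\cdot\beta'=0$. As in \eqref{eq:vert}, the condition $t_1=1$ turns the first factor into the space of three-pointed stable maps to $X_a$, with its virtual class. The second factor inserts at the node the $\beta''$-term of $r_a(\varphi\star_1\varphi)=s_a$. Summing over $\beta$ with weights $q^{L\cdot\beta}$ gives the correspondence $x\mapsto s_a\star x$.
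\end{proof}

\section{Constancy of motives}\label{sec:const}

\subsection{Families over the projective line}

\begin{theorem}\label{thm:P1}
Let $f\colon X\to\PP^1$ be smooth and projective, with connected quantum conservative fibers. Then each $r_a\colon h(X)\to h(X_a)$ is split surjective. For all $a,b$ there is a unique morphism $\tau_{ba}\colon h(X_a)\to h(X_b)$ such that
\[
\tau_{ba}\circ r_a=r_b.
\]
It is an isomorphism of algebras, and its inverse is its transpose.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:seidel} and the hypothesis, every $s_a$ is invertible in the quantum Chow ring. By \eqref{eq:aa}, the correspondence
\[
S_a\circ(s_a^{-1}\star-)\in\CH(X_a\times X)\Lq
\]
restricts to the diagonal on $X_a\times X_a$. Restriction preserves codimension and powers of $q$. Let $\rho_a$ be the component of codimension $\dim X_a$ in the coefficient of $q^0$. Then $\rho_a\colon h(X_a)\to h(X)$ is a morphism of Chow motives with $r_a\rho_a=\id$.

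By \eqref{eq:ab} we have $r_b=(s_b^{-1}\star-)\circ r_bS_ar_a$. Since $r_a(\id-\rho_ar_a)=0$, it follows that $r_b(\id-\rho_ar_a)=0$. Thus $\tau_{ba}=r_b\rho_a$ has the required property, and it is unique because $r_a$ is split surjective. Uniqueness gives $\tau_{cb}\tau_{ba}=\tau_{ca}$ and $\tau_{aa}=\id$, so $\tau_{ba}$ is an isomorphism.

Both restriction maps are algebra morphisms, and $r_a\otimes r_a$ is split surjective. Hence $\tau_{ba}$ is an algebra morphism. In cohomology it sends the restriction of a global class to the restriction of the same class, so it induces parallel transport. In particular it preserves the degree map in cohomology. As a correspondence the degree map lies in $\CH^0$, which injects into cohomology, so $\tau_{ba}$ preserves it on motives too. Therefore $\tau_{ba}$ preserves the Poincar\'e pairing, which means that $\tau_{ba}^t=\tau_{ba}^{-1}$.
\end{proof}

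Pulling a family back to each curve of a chain gives the following.

\begin{corollary}
Let $X\to B$ be a smooth projective morphism with connected quantum conservative fibers, over an arbitrary variety $B$. Two fibers over points joined by a chain of complete rational curves have isomorphic Chow motives. The induced isomorphism of Chow groups is a graded ring isomorphism that preserves Chern classes.
\end{corollary}

The last assertion holds because the Chern classes of the fibers are restrictions of those of the relative tangent bundle.

\subsection{Families over a rationally connected base}

We use two standard facts about a cycle class on a smooth projective family over a smooth variety \cite[\S3.1]{Voi2}. The locus of fibers on which it vanishes is a countable union of closed subsets. If it vanishes on every fiber, then it vanishes over a dense open subset of the base.

\begin{lemma}\label{lem:relnil}
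Let $Y\to B$ be smooth and projective, with $B$ smooth and projective. A relative correspondence $\gamma\in\CH(Y\times_BY)$ that vanishes on every fiber is nilpotent.
\end{lemma}

\begin{proof}
Suppose that $\gamma^m$ is the pushforward of a cycle $\xi$ lying over a closed subset $Z\subset B$. There is a smooth dense open $Z^\circ\subset Z$ over which the restriction of $\gamma$ vanishes. By the projection formula, $\gamma^{m+1}$ is the pushforward of a cycle over $Z$ whose restriction over $Z^\circ$ is $\gamma|_{Z^\circ}\circ\xi|_{Z^\circ}=0$. By the localization sequence, $\gamma^{m+1}$ is supported over $Z\smallsetminus Z^\circ$. Starting from $Z=B$ gives $\gamma^{\dim B+2}=0$.
\end{proof}

\begin{theorem}\label{thm:RC}
Let $B$ be smooth, projective and rationally connected. Let $f\colon X\to B$ be smooth and projective, with connected quantum conservative fibers of dimension $n$. Then all the conclusions of Theorem \ref{thm:P1} hold for $a,b\in B$. Moreover, for any fiber $F=X_a$, there is an isomorphism of relative Chow motives
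\[
h(F\times B/B)\cong h(X/B).
\]
In particular, $\CH(X)\cong\CH(F\times B)$ as graded $\CH(B)$-modules.
\end{theorem}

\begin{proof}
Any two points $a,b\in B$ lie on the image of a morphism $\PP^1\to B$. Theorem \ref{thm:P1}, applied to the pulled back family, gives an isomorphism of algebras $\tau\colon h(X_a)\to h(X_b)$ with $\tau^t=\tau^{-1}$ and
\begin{equation}\label{eq:tau}
\tau\circ r_a=r_b\quad\text{on }h(X).
\end{equation}
So far $\tau$ may depend on the curve. Once we know that $r_a$ is split surjective, \eqref{eq:tau} will determine it.

\smallskip
\emph{Step 1: a family of isomorphisms.}
By Koll\'ar's theorem \cite{Kol2}, there are a smooth irreducible variety $W$ and a dominant morphism $g\colon W\times\PP^1\to B$ with $g(W\times\{0\})=\{a\}$ and with irreducible general fiber. Let $\mathcal X\to W\times\PP^1$ be the pullback of $X$, and let $\mathcal X_w$ be its restriction to $\{w\}\times\PP^1$.

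For each $w$, Theorem \ref{thm:P1} supplies a cycle of codimension $n$ on $F\times\mathcal X_w$ whose restriction over $0$ is the diagonal of $F$. Cycles on the varieties $F\times\mathcal X_w$ are parametrized by countably many varieties over $W$. In each of them, the condition over $0$ defines a countable union of closed subsets. One of these subsets must dominate $W$. After shrinking $W$, it contains a locally closed subvariety that is finite and \'etale over $W$. Push the universal cycle forward from this cover and divide by the degree. We obtain $R\in\CH^n(F\times\mathcal X)$ whose restriction over every point $(w,0)$ is the diagonal. By Theorem \ref{thm:P1}, its restriction over any point $y\in W\times\PP^1$ is an isomorphism
\[
R_y\colon h(F)\longrightarrow h(X_{g(y)}).
\]

\smallskip
\emph{Step 2: descent to $B$.}
Choose a locally closed subvariety $Z\subset W\times\PP^1$ that is finite and \'etale over a dense open subset of $B$. Restrict $R$ over $Z$, push it forward, divide by the degree, and take the closure. This gives $\rho'\in\CH^n(F\times X)$.

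For general $b$, the morphism $r_b\rho'$ is the average of the $R_y$ over $y\in Z\cap g^{-1}(b)$. Since $g^{-1}(b)$ is irreducible, these cycles are algebraically equivalent on $F\times X_b$. For any one of these points $y$, the correspondence $R_y^{-1}r_b\rho'-\id$ is therefore algebraically trivial, and it is nilpotent by Theorem \ref{thm:VV}. Thus $r_b\rho'$ is an isomorphism. By \eqref{eq:tau}, so is $r_a\rho'$. The morphism
\[
\rho=\rho'\circ(r_a\rho')^{-1}
\]
satisfies $r_a\rho=\id$. This proves the first assertion, with $\tau_{ba}=r_b\rho$.

\smallskip
\emph{Step 3: the relative motive.}
Since $F\times X=(F\times B)\times_BX$, we can regard $\rho$ as a relative correspondence of degree zero from $F\times B$ to $X$. Its fiber at $b$ is $\tau_{ba}$, whose inverse is its transpose. Hence the relative correspondences $\rho^t\rho-\id$ and $\rho\rho^t-\id$ vanish on every fiber. They are nilpotent by Lemma \ref{lem:relnil}. Both composites are therefore invertible, and $\rho$ is an isomorphism of relative motives.
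\end{proof}

Together with Theorem \ref{thm:nil}, this proves the theorem of the introduction.

\begin{remark}
The isomorphism $\CH(X)\cong\CH(F\times B)$ cannot in general be chosen multiplicative over $\CH(B)$. Take $X=\PP(E)$, where $E$ has rank two on $B=\PP^2$ and $c_1(E)^2\ne4c_2(E)$. No divisor class on $X$ of nonzero degree on the fibers has square zero, whereas $\PP^1\times B$ has such a class.
\end{remark}

\end{document}
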